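\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rmk}{Remark}
\newenvironment{pf}[1][Proof]{\noindent{\bf #1:}}{\hfill$\Box$\par\medskip}

\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}
\def\mbR{\mathbb{R}}
\def\mbZ{\mathbb{Z}}
\def\mbT{\mathbb{T}}
\def\mcA{\mathcal{A}}
\def\mcC{\mathcal{C}}
\def\mcE{\mathcal{E}}
\def\mcF{\mathcal{F}}
\def\mcK{\mathcal{K}}
\def\mcP{\mathcal{P}}
\def\mcX{\mathcal{X}}
\def\mfb{\mathfrak{b}}
\def\be{\mathbf{e}}
\def\bt{\mathbf{t}}
\def\jl{\langle\ell\rangle}

\begin{document}

\title[Resonant Euler flows in periodic nozzles]{Existence of Three-Dimensional Steady Subsonic Euler Flows with Resonant Bernoulli Surfaces in Periodic Nozzles}
\author{Claude}
\date{Autonomous unpublished manuscript}

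\begin{abstract}
We construct classical steady subsonic Euler flows with nonconstant Bernoulli function in every three-dimensional periodic nozzle close to a circular pipe. No symmetry of the nozzle is assumed. The Bernoulli function and the rotation number of the streamlines are prescribed functions of the mass flux, and they determine the flow locally uniquely. The rotation number may vary, so that a dense set of Bernoulli surfaces is resonant. This is the situation in which Grad's argument predicts that classical solutions fail to exist. We show that all the resonant surfaces survive if the shear is weak compared with the gradient of the Bernoulli function. The number of derivatives in which the flow is stable is identified up to an absolute additive constant. The same method gives sheared, confining magnetohydrostatic equilibria on an open set of toroidal domains in $\mbR^3$.
\end{abstract}

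\maketitle

\section{Introduction and Main Results}\label{SecIntro}

Steady subsonic flows with vorticity in infinitely long nozzles are well understood when a stream function is available. Planar flows were constructed in \cite{XX,DXX,CHWX} and axially symmetric flows in \cite{DD}. Chen and Xie \cite{CX}, answering a question of Nirenberg, obtained periodic flows in planar periodic nozzles when the prescribed Bernoulli function is nearly constant. In three dimensions without symmetry, the existence theory concerns potential flows \cite{DXY}, or bounded domains which every particle leaves in finite time \cite{Alber,CX3,BW}.

This paper treats the periodic problem in three dimensions. The steady isentropic Euler equations are
\begin{equation}\label{Euler}
\Div(\rho u)=0,\qquad \Div(\rho u\otimes u)+\nabla p=0 .
\end{equation}
The pressure $p=p(\rho)$ is smooth, $c^2=p'(\rho)>0$, and a flow is subsonic if $|u|<c$. We also allow incompressible flows, for which $\rho\equiv1$ and $c=\infty$. After scaling, the period is $2\pi$. Put $\mbT=\mbR/2\pi\mbZ$. In cylindrical coordinates $(r,\theta,x_3)$ the nozzle is
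\[
\Omega=\{x\in\mbR^2\times\mbT:\ r<f(\theta,x_3)\},
\]
where $f>0$ is smooth. With $\vec n$ the unit normal, the boundary condition is
\begin{equation}\label{slip}
u\cdot\vec n=0\quad\text{on }\partial\Omega .
\end{equation}
Let $h$ be the enthalpy, $h'(\rho)=c^2/\rho$ (for incompressible flows, $h=p$). In terms of the Bernoulli function $B=|u|^2/2+h$, the momentum equation reads
\begin{equation}\label{Crocco}
u\times\curl u=\nabla B .
\end{equation}

The periodic problem has an obstruction which is absent in the plane. The regular level sets of $B$ are invariant tori, and the motion on each of them is conjugate to a linear one \cite{Arnold}. Call such a torus \emph{resonant} if its rotation number is rational. On a resonant torus all streamlines must close up, and they must all have the same period. If the rotation number varies from torus to torus, that is, if the flow has \emph{shear}, then these conditions have to hold on a dense set of tori.

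For incompressible flows, \eqref{Crocco} is also the equation of magnetohydrostatics, with magnetic field $u$ and plasma pressure $-B$. In that setting the obstruction led Grad \cite{Grad} to conjecture that there is no general class of non-symmetric equilibria with smooth pressure; see \cite{CDG} for a precise version. The usual expectation for a general domain is that either the pressure flattens at the resonant tori or the current is singular there \cite{HK}. The solutions in \cite{BL,ELP} have piecewise constant pressure and current sheets. Those in \cite{Lortz,DEG} have a reflection symmetry and closed field lines. Recently G\'omez-Serrano, Liehr and Taylor \cite{GLT} and Landreman \cite{Land} found smooth counterexamples to the conjecture; see also \cite{EPP,dLS}. One of Landreman's explicit families has shear. In these examples the domain is produced together with the solution, so they do not show what happens to the resonant tori when the wall is given and arbitrary. That is the question studied here.

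We first describe the data. Let
\[
M=D\times\mbT,\qquad D=\{y\in\mbR^2:\ s\le s_1\},\qquad s=|y|^2/2 .
\]
We write points of $M$ as $(y,z)$, identify $y$ with the vector $(y_1,y_2,0)=\nabla s$, and put $y^\perp=\be_3\times y$. Given smooth functions $b(s)$ and $\iota(s)$, set
\[
V=\be_3+\iota(s)\,y^\perp .
\]
A flow \emph{has the profiles} $(b,\iota)$ if there is a diffeomorphism $X:M\to\bar\Omega$, called its flux coordinates, such that
\begin{equation}\label{flux}
(\rho u)\circ X=\frac{DX\,V}{J},\qquad B\circ X=b(s),\qquad J=\det DX>0 .
\end{equation}
Thus the Bernoulli surface which encloses the mass flux $2\pi s$ carries the value $b(s)$ and has the rotation number $\iota(s)$. These are the data proposed by Kruskal and Kulsrud \cite{KK} for plasma equilibria.

We take the profiles from a smooth subsonic columnar flow in the pipe $\{r\le R\}$,
\begin{equation}\label{columnar}
\bar u=w(r)\be_3+r\omega(r)\be_\theta,\qquad \bar h_r=r\omega^2,\qquad \iota=\omega/w .
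\end{equation}
Its flux coordinates $\bar X$ are given by $s=\int_0^r\bar\rho wr\,dr$, with the same angle $\theta$ and with $z=x_3$. We assume that for some $c_0>0$,
\begin{equation}\label{stable}
w>0,\qquad \omega\ne0,\qquad (\bar\rho|\bar u|^2)_r+4\bar\rho r\omega^2\le -c_0r\qquad\text{on }[0,R].
\end{equation}
An arithmetic condition is imposed only on the axis and on the wall: for some $c_1,\tau>0$,
\begin{equation}\label{DC}
|n+m\iota|\ge c_1(|m|+|n|)^{-\tau}\quad\text{at } s=0\text{ and }s=s_1,\quad\text{for all }(m,n)\in\mbZ^2\setminus\{0\}.
\end{equation}
Since $\bar\rho_r\ge0$, \eqref{stable} gives $\bar B_r\le-r\omega^2$. For $0<r\le R$ we may therefore define $\nu(r)\in(0,\infty]$ by
\begin{equation}\label{nu}
\nu(\nu+1)=-\frac{2\iota^2\bar B_r}{r\,w^2\,\iota_r^2},\qquad\text{and we put}\quad \nu_*=\inf_{0<r\le R}\nu(r).
\end{equation}
This is Suydam's exponent \cite{Suydam,Newcomb}. It is large when the shear is weak.

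\begin{thm}\label{Main}
There is an absolute constant $N_0$ with the following property. Let the flow \eqref{columnar} satisfy \eqref{stable} and \eqref{DC}, and let $k$ be an integer with
\[
N_0\le k\le\nu_*-N_0 .
\]
Then there are positive constants $N,\epsilon_0,\epsilon_1,C$ such that the following holds for every periodic nozzle with $\|f-R\|_{C^N}=\epsilon\le\epsilon_0$.
\begin{enumerate}
\item[1.] (Existence) The problem \eqref{Euler}, \eqref{slip} has a periodic, uniformly subsonic solution $(\rho,u)\in C^k(\bar\Omega)$ with $u_3>0$ and with the same profiles $(b,\iota)$ as the columnar flow. In particular, every resonant Bernoulli surface persists, and $\nabla B\neq0$ on it.
\item[2.] (Stability) The flux coordinates satisfy $\|X-\bar X\|_{C^{k+1}}\le C\epsilon$. With the columnar flow extended smoothly beyond $r=R$,
\begin{equation}\label{stab}
\|(\rho,u,B)-(\bar\rho,\bar u,\bar B)\|_{C^k(\bar\Omega)}\le C\epsilon .
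\end{equation}
\item[3.] (Uniqueness) This is the only solution in $\Omega$ which has these profiles and satisfies $\|X-\bar X\|_{C^k}+\|\rho-\bar\rho\|_{C^0}\le\epsilon_1$.
\end{enumerate}
\end{thm}

The next result shows that the upper bound on $k$ is optimal up to the constant $N_0$.

\begin{thm}\label{Sharp}
In the setting of Theorem \ref{Main}, suppose that $\iota_r\ne0$ on $(0,R]$. Let $r_0\in(0,R)$ be a radius at which $\iota=-n/m$ is rational. Let $B_\epsilon$ be the Bernoulli function of the flow in the nozzle $f=R+\epsilon\cos(m\theta+nx_3)$. Then for every real $\kappa>\nu(r_0)$, and on every neighborhood of $\{r=r_0\}$,
\[
\epsilon^{-1}\|B_\epsilon-\bar B\|_{C^\kappa}\to\infty\qquad\text{as }\epsilon\to0^+ .
\]
In particular, \eqref{stab} fails for every $k>\nu_*$.
\end{thm}

The method does not need a columnar background. For an application to plasma confinement, let $(r,\varphi,x_3)$ be cylindrical coordinates in $\mbR^3$ and consider the Solov'ev tokamak \cite{Sol}
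\begin{equation}\label{Solovev}
\psi=\tfrac12(r^2-1)^2+\tfrac12r^2x_3^2,\qquad \bar u=\nabla\psi\times\nabla\varphi+I\nabla\varphi,\qquad \bar B=5\psi,\qquad\rho\equiv1 .
\end{equation}

\begin{thm}\label{Tokamak}
Let $k\ge1$. For almost every $I\ge5$ and almost every sufficiently small $\delta>0$, there are $N$ and $\epsilon_0>0$ with the following property. Let $\Omega$ be the image of the solid torus $\{\psi<\delta\}$ under any smooth diffeomorphism which is $\epsilon_0$-close to the identity in $C^N$. Then $\Omega$ carries a $C^k$ magnetohydrostatic equilibrium, tangent to the boundary, with the same profiles as \eqref{Solovev}. Its field vanishes nowhere, its pressure decreases strictly outward across nested tori, and its rotation number is strictly monotone.
\end{thm}

We add two remarks on these results.

\begin{rmk}
{\rm The hypotheses of Theorem \ref{Main} are easy to meet. Take $R=1$, $w=w_0(1-\lambda r^2)$ and $\iota=\iota_0(1+\delta r^2)$, where $\lambda,\delta\in(0,1)$ and $w_0$ is below the sound speed on the axis. For small $\iota_0\neq0$, the flow is subsonic, \eqref{stable} holds, and $\nu_*$ is of order $1/\delta$ as $\delta\to0$. Condition \eqref{DC} holds for almost all $(\iota_0,\delta)$. The variation of the Bernoulli function need not be small, and the resonant surfaces are dense for every $\delta>0$. On the other hand, the constant $N_0$ given by our proof is large, and we obtain nothing for strong shear or for nozzles far from a pipe.}
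\end{rmk}

\begin{rmk}
{\rm Several ingredients are classical. We use Hamada's coordinates \cite{Hamada}, and our quadratic form is a compressible version of the one in the energy principle \cite{BFKK,Newcomb}. The power law for one linearized mode at one resonant surface goes back to \cite{Suydam,Newcomb,Mercier}. It is known from Friedrichs \cite{Fr} and Moser \cite{Moser} that a degenerate first order system with a large positive zeroth order term has solutions with finitely many derivatives. The main new step is Lemma \ref{Orth}. It makes this mechanism work at all resonant surfaces at once, for coefficients which couple all Fourier modes, and without dividing by $n+m\iota$ in the interior.}
\end{rmk}

The paper is arranged as follows. In Section \ref{SecForm} we write the equations in flux coordinates, state a general perturbation theorem, and deduce Theorems \ref{Main} and \ref{Tokamak} from it. Section \ref{SecLin} solves the linearized problem. In Section \ref{SecEuler} we prove the general theorem by a Nash--Moser iteration and an energy argument, and then prove Theorem \ref{Sharp}.

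\section{Flux Coordinate Formulation of the Euler Flows and Proofs of Theorems \ref{Main} and \ref{Tokamak}}\label{SecForm}

\subsection{Bernoulli's Law and the Equations in Flux Coordinates}
From now on a prime denotes $d/ds$, and $Vg$ means $V\cdot\nabla g=(\partial_z+\iota\partial_\theta)g$. The volume element of $M$ is $ds\,d\theta\,dz$. We shall use the identities
\begin{equation}\label{ident}
V\times y^\perp=-y,\qquad \curl(\mu y)=-(\partial_\theta\mu)V+(V\mu)y^\perp .
\end{equation}

Fix the profiles, and let $X$ be an embedding of $M$ close to the flux coordinates of a subsonic flow. Define the momentum $\rho u$ by \eqref{flux}. Define $\rho$ as the nearby subsonic root of Bernoulli's law $|\rho u|^2/(2\rho^2)+h(\rho)=b(s)$, or as $1$ in the incompressible case. Since $V$ is divergence free and tangent to $\partial M$, the continuity equation and \eqref{slip} hold automatically. We regard $\rho$ and $u$ as functions on $M$ and put
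\[
\alpha=DX^Tu,\qquad \gamma=J\rho\,b'(s).
\]
Multiplying \eqref{Crocco} by $\rho$ and pulling it back to $M$, we find that it is equivalent to
\begin{equation}\label{E}
\mcE(X):=V\times\curl\alpha-\gamma y=0 .
\end{equation}
We shall solve the stronger system
\begin{equation}\label{F}
\mcF_1:=\curl\alpha-\sigma V+\beta y^\perp=0,\qquad \mcF_2:=\gamma-\beta=0,
\end{equation}
for $X$ and two functions $\sigma(s)$, $\beta(s)$. It implies \eqref{E}, because $\mcE=V\times\mcF_1-\mcF_2\,y$.

\subsection{The Linearized Equations}
Vary $X$ in the direction $DX\,\xi$, and $(\sigma,\beta)$ in the direction $(\dot\sigma,\dot\beta)$. Set
\[
U[\xi]=(Q,\chi),\qquad Q=\curl(\xi\times V),\qquad \chi=y\cdot\xi .
\]
This depends only on the horizontal field $\xi_\perp=\xi-\xi^zV$. With $[\cdot,\cdot]$ the Lie bracket, $Q=[V,\xi_\perp]-V\Div\xi_\perp$. Hence
\begin{equation}\label{constraint}
\Div Q=0,\qquad y\cdot Q=V\chi,
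\end{equation}
and $Q^z=-\Div\xi_\perp$. At a fixed point of physical space, the momentum varies by $q=DX\,Q/J$ and the label $s$ varies by $-\chi$. By Bernoulli's law, the density and the velocity vary by
\[
\dot\rho=-\frac{\rho b'\chi+u\cdot q}{c^2-|u|^2},\qquad \dot u=\frac{q-\dot\rho u}{\rho}.
\]
Put $\dot\alpha=DX^T\dot u$ and $\dot\gamma=J(\dot\rho b'-\rho b''\chi)$. Define a $4\times4$ matrix function $H$ on $M$ by
\[
HU=\big(\dot\alpha+\beta\chi\be_3,\ -\dot\gamma+\beta Q^z-\beta'\chi\big),\qquad U=(Q,\chi)\in\mbR^3\times\mbR .
\]
Its quadratic form is
\begin{equation}\label{Hform}
U\cdot HU=J\Big(\frac{|q|^2}{\rho}+\frac{(\rho b'\chi+u\cdot q)^2}{\rho(c^2-|u|^2)}+\rho b''\chi^2\Big)+2\beta\chi Q^z-\beta'\chi^2 .
\end{equation}
For subsonic flows it is positive definite on $\{\chi=0\}$.

The variations of $\alpha$ and $\gamma$ at a fixed point of $M$ contain in addition their Lie derivatives. They equal $\dot\alpha+\nabla(\xi\cdot\alpha)-\xi\times\curl\alpha$ and $\dot\gamma+\Div(\gamma\xi)$. Put
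\begin{equation}\label{Gg}
(G,g)=HU-(\sigma\,\xi\times V,0),\qquad \mu=\beta\xi^z .
\end{equation}
Using $\xi\times y^\perp=\chi\be_3-\xi^zy$, we obtain
\begin{equation}\label{lin}
\begin{aligned}
\delta\mcF_1&=\curl(G-\mu y)-\dot\sigma V+\dot\beta y^\perp-\curl(\xi\times\mcF_1),\\
\delta\mcF_2&=-g+V\mu-\dot\beta+\Div(\mcF_2\,\xi).
\end{aligned}
\end{equation}
At a solution of \eqref{F}, it follows from \eqref{ident} that
\begin{equation}\label{linE}
\delta\mcE=V\times\curl G+g\,y .
\end{equation}

The term $\sigma\xi\times V$ enters only through its curl, which is $\sigma Q-\sigma'\chi V$. If $\xi$ is tangent to $\partial M$, this curl is also tangent to $\partial M$, so its extension by zero is divergence free. Let $\Gamma$ be the standard fundamental solution of $-\Delta$ on $\mbR^2\times\mbT$, and let $\mcP v=\curl(\Gamma*(1_Mv))|_M$. Define
\[
\mcA=H+\mcC,\qquad \mcC U=\big(-\mcP(\sigma Q-\sigma'\chi V),0\big).
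\]
For tangent $\xi$, formulas \eqref{lin} and \eqref{linE} then also hold with $(G,g)=\mcA U$. We record that
\begin{equation}\label{BS}
\|\mcP v\|_{H^j(M)}\le C\|v\|_{H^{j-1}(M)},\qquad
\|\mcP v\|_{L^2}\le C\delta^{1/2}\|v\|_{L^2}\ \text{ if }v=0\text{ for }|y|>\delta .
\end{equation}
The first bound, for $j\geq1$, is the usual regularity of volume potentials. The second follows from Schur's test and $|\nabla\Gamma(x)|\le C|x|^{-2}$, with a constant which stays bounded as $s_1$ decreases.

Let $\mcK$ be the closure in $L^2(M)$ of the set of all $U[\xi]$ with $\xi$ smooth and tangent to $\partial M$. This space depends on $\iota$ but not on $X$. For $U=(Q,\chi)$ and $W=(G,g)$ we write
\begin{gather*}
Q^s=y\cdot Q,\qquad Q^\theta=\nabla\theta\cdot Q,\qquad P=\bt\cdot Q,\quad\text{where }\bt=\nabla\theta-\iota\be_3,\\
G_s=\frac{y\cdot G}{2s},\qquad G_\theta=y^\perp\cdot G,\qquad Z=V\cdot G .
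\end{gather*}
Away from the axis,
\begin{equation}\label{pairing}
U\cdot W=Q^sG_s+PG_\theta+Q^zZ+\chi g .
\end{equation}
For an integer $j\ge1$ and a smooth function $\vartheta(s)$ which vanishes near $s=0$, put
\[
\mfb_j(U,W)=U\cdot W+2j\iota'\chi G_\theta+\vartheta\big(2\chi P+(2j+1)\iota'\chi^2\big).
\]
We need two conditions on the background flow.
\begin{enumerate}
\item[(A)] There is $c_2>0$ such that $\langle\mcA U,U\rangle_{L^2}\ge c_2\|U\|_{L^2}^2$ for all $U\in\mcK$.
\item[(B$_j$)] For some $\vartheta$ as above, and at every point of $M$, one has $\mfb_j(U,W)>0$ whenever $U\in\mbR^4\setminus\{0\}$, $W=HU$ and $Q^s=Z=0$.
\end{enumerate}

\begin{thm}\label{General}
There is an absolute constant $N_0$ with the following property. Let $(\bar X,\bar\sigma,\bar\beta)$ be a smooth subsonic solution of \eqref{F}, where $\bar X$ embeds $M$ in $\mbR^2\times\mbT$ or in $\mbR^3$, and $b'\ne0$ on $[0,s_1]$. Let $k\ge N_0$. Assume \eqref{DC}, {\rm(A)}, and {\rm(B$_j$)} for $1\le j\le k+N_0$. Then there are $N,\epsilon_0,\epsilon_1,C>0$ such that, for every smooth embedding $\Phi$ of $\bar X(M)$ with $\|\Phi-\mathrm{id}\|_{C^N}=\epsilon\le\epsilon_0$, the system \eqref{F} has a solution with $X(M)=\Phi(\bar X(M))$ and
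\[
\|(X,\sigma,\beta)-(\bar X,\bar\sigma,\bar\beta)\|_{C^{k+1}(M)}\le C\epsilon .
\]
Every solution $\tilde X$ of \eqref{E} with the same image and with $\|\tilde X-\bar X\|_{C^k}\le\epsilon_1$ defines the same flow as $X$.
\end{thm}

This is proved in Sections \ref{SecLin} and \ref{SecEuler}. In the rest of this section we verify its hypotheses for the two families of background flows, and omit the bars.

\subsection{Columnar Flows and Proof of Theorem \ref{Main}}
The flow \eqref{columnar} solves \eqref{F} with
\begin{equation}\label{colid}
J=rr'=\frac1{\rho w},\qquad \sigma=(r^2\omega)',\qquad \beta=\frac{b'}{w}=w'+\iota\sigma .
\end{equation}
Since $B_r\le-r\omega^2$, we have $b'<0$ on $[0,s_1]$.

\begin{lem}\label{LemA}
Condition \eqref{stable} implies {\rm(A)}.
\end{lem}
\begin{pf}
It suffices to consider $U=U[\xi]$ with $\xi=\chi\partial_s+\eta\partial_\theta$ smooth and tangent to $\partial M$. Then
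\begin{equation}\label{eta}
\xi\times V=\eta y-\chi\bt,\qquad P=V\eta-\iota'\chi .
\end{equation}
The field $\xi\times V$ is normal to $\partial M$, so $Q$ is orthogonal to all curl free fields. Hence $\langle\mcC U,U\rangle=-\int\sigma(\xi\times V)\cdot Q$. An integration by parts on each torus $\{s=\mathrm{const}\}$ gives
\begin{equation}\label{helicity}
-\int\sigma(\xi\times V)\cdot Q=\int\sigma(2\chi P+\iota'\chi^2).
\end{equation}
Both identities hold for any function $\sigma(s)$. Split $\sigma$ into a part supported in a thin tube around the axis and a part which vanishes near the axis. Use \eqref{BS} for the first part and \eqref{helicity} for the second. Together with \eqref{Hform}, this yields $\langle\mcA U,U\rangle\ge C^{-1}\|Q\|^2-C\|\chi\|^2$. It remains to prove that $\langle\mcA U,U\rangle\ge C^{-1}\|\chi\|^2$.

For any real $\varrho$, the first two terms in the bracket in \eqref{Hform} add up to at least
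\[
|q-\varrho u|^2/\rho-2\varrho b'\chi-c^2\varrho^2/\rho .
\]
Take $\varrho=-\rho'\chi$, so that $c^2\varrho^2/\rho=\rho'r\omega^2r'\chi^2$; for incompressible flows the terms with $\varrho$ are absent. Put $\tilde Q=Q+(\rho'/\rho)\chi V$. By \eqref{colid}, the integrand $U\cdot HU+\sigma(2\chi P+\iota'\chi^2)$ is at least
\begin{equation}\label{squares}
w\Big[(r'Q^s)^2+r^2\Big(\tilde Q^\theta+\frac{\sigma\chi}{wr^2}\Big)^2+\Big(\tilde Q^z+\frac{w'\chi}{w}\Big)^2\Big]-\Big(\frac{2\sigma\iota r'}{r}+\frac{\rho'r\omega^2r'}{\rho w}\Big)\chi^2 .
\end{equation}
The coefficients depend only on $s$, so we may treat each Fourier mode $\exp(i(m\theta+nz))$ separately. Let $(m,n)\ne0$, and write
\[
\chi=\rho w\phi,\qquad F=nw+m\omega,\qquad L=m^2+n^2r^2,\qquad E=\rho|u|^2 .
\]
By \eqref{constraint}, $Q^s=iF\rho\phi$ and
\[
m\Big(\tilde Q^\theta+\frac{\sigma\chi}{wr^2}\Big)+n\Big(\tilde Q^z+\frac{w'\chi}{w}\Big)=-\frac{\rho r'}{r}(rF\phi_r-2m\omega\phi).
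\]
By the Cauchy--Schwarz inequality, the integral of \eqref{squares} in $s$ is therefore at least
\[
\int\Big[\frac{\rho F^2}{r}|\phi|^2+\frac{\rho}{rL}|rF\phi_r-2m\omega\phi|^2-\Big(\frac{4\rho\omega^2}{r}+(\rho\omega^2)_r\Big)|\phi|^2\Big]dr .
\]
As in \cite{Newcomb}, we expand the square and use
\[
r|\phi_r|^2=r^3|(\phi/r)_r|^2+(|\phi|^2)_r-\frac{|\phi|^2}{r},\qquad \frac{\rho F(F-2m\omega)}{L}=\frac{n^2E}{L}-\rho\omega^2 .
\]
After an integration by parts, the integral becomes
\begin{equation}\label{Newcomb}
\begin{aligned}
\int\Big[\frac{\rho F^2r^3}{L}|(\phi/r)_r|^2&+\Big(\frac{L-1}{L}\,\frac{\rho F^2}{r}+\frac{2n^4rE}{L^2}\Big)|\phi|^2\\
&-\frac{n^2}{L}(E_r+4\rho r\omega^2)|\phi|^2\Big]dr .
\end{aligned}
\end{equation}
The boundary term is $\rho F(F-2m\omega)|\phi|^2/L$. It vanishes at $r=R$. It also vanishes at $r=0$, since $\phi=O(r)$, and $\phi=O(r^2)$ if $m=0$.

The middle term in \eqref{Newcomb} is nonnegative. For $m\ne0$ this holds because $L\ge1$. For $m=0$ its coefficient is $\rho F^2/r+(2E-\rho w^2)/r^3$. If $|n|\ge\frac12|m|\min|\iota|$, then $n^2/L\ge C^{-1}$, and by \eqref{stable} the last term controls $\int r|\phi|^2dr$. Otherwise $F^2/L\ge C^{-1}$, and the first term controls $\int r|\phi|^2dr$ by Poincar\'e's inequality for the radial function $\phi/r$ in a four-dimensional ball.

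For the mode $(0,0)$ we have $Q^z=-\chi'$. Keeping only the last square in \eqref{squares} gives the same lower bound as for $m=0$, $n\neq0$, without the term $\rho F^2|\phi|^2/r$, which was not needed. Summation over the modes completes the proof.
\end{pf}

\begin{lem}\label{LemB}
If \eqref{stable} holds and $1\le j<\nu_*+\frac12$, then {\rm(B$_j$)} holds.
\end{lem}
\begin{pf}
Let $W=HU$. We have $wZ=u\cdot\dot u+b'\chi$. By Bernoulli's law, $Z=0$ therefore forces $\dot\rho=0$, and so $\dot u=w\,DX\,Q$. If also $s>0$ and $Q^s=0$, then
\[
w^2(\iota r^2Q^\theta+Q^z)=-b'\chi,\qquad G_\theta=wr^2Q^\theta,\qquad g=\frac{b'}{w}Q^z+\frac{b'w'}{w^2}\chi .
\]
Substituting $Q^\theta=P+\iota Q^z$ and writing $S=1+\iota^2r^2$, we find
\begin{equation}\label{plane}
\begin{gathered}
G_\theta=a_1P+a_2\chi,\qquad g=a_2P+a_3\chi,\\
a_1=\frac{wr^2}{S},\qquad a_2=-\frac{\iota r^2b'}{wS},\qquad a_3=\frac{b'w'}{w^2}-\frac{b'^2}{w^3S}.
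\end{gathered}
\end{equation}
By \eqref{colid}, $b'=Sww'+\iota\iota'r^2w^2+2\iota^2w^2rr'$. Consequently
\begin{equation}\label{Suydam}
a_3-a_2\iota'=-\frac{2\iota^2rr'b'}{wS}>0,\qquad\text{and}\qquad a_3-a_2\iota'=\nu(\nu+1)a_1\iota'^2\quad\text{where }\iota'\ne0 .
\end{equation}
For the choice $\vartheta=\vartheta_*:=a_1\iota'/2-a_2$, formulas \eqref{pairing} and \eqref{plane} give
\[
\mfb_j(U,W)=a_1\big(P+(j+\tfrac12)\iota'\chi\big)^2+\big(a_3-a_2\iota'-(j^2-\tfrac14)a_1\iota'^2\big)\chi^2 .
\]
This is positive definite for $s>0$, because $j^2-\frac14<\nu(\nu+1)$.

On the axis, $Z=0$ gives $U\cdot W=w|DX\,(Q^1,Q^2,0)|^2+a_3\chi^2$. There $a_2=0$, so $a_3>0$ by \eqref{Suydam}. Since $G_\theta=O(|y||U|)$, the choice $\vartheta=0$ works in a neighborhood of the axis. As $\mfb_j$ is affine in $\vartheta$, we may take $\vartheta_*$ times a cutoff function which rises from $0$ to $1$ inside this neighborhood.
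\end{pf}

The nozzle $\Omega$ is the image of the pipe under a map $\Phi$ with $\|\Phi-\mathrm{id}\|_{C^N}\le C\|f-R\|_{C^N}$. Thus Theorem \ref{Main} follows from Theorem \ref{General} and Lemmas \ref{LemA} and \ref{LemB}.

\subsection{Toroidal Flows and Proof of Theorem \ref{Tokamak}}
The function $\psi$ in \eqref{Solovev} satisfies $r(\psi_r/r)_r+\psi_{x_3x_3}=5r^2$. This is the Grad--Shafranov equation, so \eqref{Crocco} holds. With $v=r^2$, the particle paths satisfy
\[
\frac{dv}{dt}=-2vx_3,\qquad \frac{dx_3}{dt}=2(v-1)+x_3^2,\qquad \frac{d\varphi}{dt}=\frac Iv .
\]
The first two equations are Hamiltonian, with a nondegenerate center at $(1,0)$. By the area-preserving Morse lemma \cite{CV}, there are smooth area-preserving coordinates near this point in which $\psi$ is radial. In these coordinates the motion is a rotation, whose polar angle we call $\theta$.

Let $\langle\cdot\rangle$ denote the time average over an orbit. Integration in $\theta$ yields a smooth function $\zeta(v,x_3)$ with $d\zeta/dt=I(\langle1/v\rangle-1/v)$. Then $z=\varphi+\zeta$ increases at the rate $1/J:=I\langle1/v\rangle$, which depends only on $\psi$. Let $2\pi s$ be the flux of $u$ through a meridional section of the region inside a level set of $\psi$. With the proper orientation of $\theta$, we obtain smooth flux coordinates with Jacobian $J=J(s)$. Thus $\gamma=Jb'=:\beta(s)$. Equation \eqref{E} gives $\curl\alpha=\sigma V-\beta y^\perp$ with $V\sigma=0$. Since $\sigma$ is independent of $z$ and $\iota\neq0$, we have $\sigma=\sigma(s)$, and \eqref{F} holds.

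In the variables $v$ and $\sqrt v\,x_3$ the level sets of $\psi$ are circles, and one finds
\[
\frac1{|\iota|}=\frac I{2\pi}\oint\frac{dt}{v}=\frac I{4\pi}\int_0^{2\pi}\big(1+\sqrt{2\psi}\cos t\big)^{-3/2}dt=\frac I2\Big(1+\frac{15}8\psi+O(\psi^2)\Big).
\]
So $\iota'\ne0$ near the axis, and \eqref{DC} holds for almost all $I$ and almost all small $\delta$.

Up to errors $o(\psi)$, we have $\langle(v-1)^2\rangle=\langle x_3^2\rangle=\psi$. The equation for $x_3$ gives $\langle v-1\rangle=-\langle x_3^2\rangle/2$. Hence $\langle1/v\rangle=1+\frac32\psi+o(\psi)$. The linear part of $\zeta$ is $Ix_3/2$, so $|\nabla_xz|^2=1+I^2/4$ on the axis. Formula \eqref{Hform} now reads
\[
U\cdot HU=J\big(|q|^2+2Jb'\chi\,q\cdot\nabla_xz-b'(\log J)'\chi^2\big).
\]
This is positive definite if $-b'(\log J)'>J^2b'^2|\nabla_xz|^2$, which is a magnetic well condition of the type found in \cite{Sol,LRS}. On the axis it becomes $15/2>25/4+25/I^2$, which holds for $I\ge5$. So $H$ is uniformly positive definite near the axis. As $\delta\to0$, the norm of $\mcC$ tends to zero by \eqref{BS}, and $G_\theta=O(|y||U|)$. For small $\delta$ we therefore have (A), and also (B$_j$) with $\vartheta=0$ for any given finite range of $j$. Theorem \ref{Tokamak} now follows from Theorem \ref{General}.

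\section{Analysis of the Linearized Boundary Value Problem}\label{SecLin}

We study the following problem: given $F$, find
\begin{equation}\label{LP}
U\in\mcK\qquad\text{such that}\qquad W:=\mcA U-F\in\mcK^\perp .
\end{equation}
Under (A) it has a unique solution in $L^2$. The difficulty lies in the derivatives across the tori. Near the axis and the wall they can be computed from the equations, at the cost of many derivatives along the tori. In the interior $V\cdot\nabla$ is not invertible, and we use an energy identity instead.

Rotations in $y$ and translations in $z$ define an action of $\mbT^2$ on functions and on vector fields. Denote its generators by $T_1,T_2$. For $\ell=(m,n)\in\mbZ^2$, let $U_\ell$ be the Fourier mode of $U$ on which $T_1=im$ and $T_2=in$. The spaces $\mcK$ and $\mcK^\perp$ are invariant, so their complexifications contain the modes of their elements. The operator $\mcC$ commutes with the action.

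Fix an integer $\bar k$, and let $K\ge\bar k$ be a large integer depending on $\bar k$ and $\tau$. Put $\jl=1+|\ell|$. For $t\ge0$, let $\mcX^t$ be the space with the norm
\[
\|U\|_t^2=\sum_\ell\|U_\ell\|^2_{H^t(D)}+[U]_t^2,\qquad [U]_t^2=\sum_\ell\jl^{2Kt}\|U_\ell\|^2_{L^2(D)} .
\]
Thus $\partial_{y_i}$ has weight $1$, while $\partial_\theta$ and $\partial_z$ have weight $1/K$. These norms satisfy the usual interpolation inequalities, and $\mcX^j\subset H^j(M)$. Let $|U|_j$ be the supremum of all derivatives of total weight at most $j$. Then $\|U\|_j\le C|U|_j\le C\|U\|_{j+2}$ for integers $j$.

\subsection{Estimates across the Resonant Surfaces}
Every $U=(Q,\chi)\in\mcK$ satisfies \eqref{constraint} in the sense of distributions, and $Q$ has zero normal trace. Its mode $\ell=0$ satisfies
\begin{equation}\label{zero}
\chi_0(s)=-\int_0^sQ_0^z\,ds,\qquad \chi_0(s_1)=0,\qquad Q_0=Q_0^zV-\iota'\chi_0\,y^\perp .
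\end{equation}
Indeed, these relations hold for $U[\xi]$ and pass to the limit in $L^2$. If $W=(G,g)\in\mcK^\perp$, then testing with compactly supported $\xi$ gives
\begin{equation}\label{dual}
V\times\curl G+g\,y=0 .
\end{equation}
With $\varpi=\be_3\cdot\curl G$, it follows that
\begin{equation}\label{dual2}
\curl G=\varpi V+g\,y^\perp,\qquad V\varpi+\partial_\theta g=0 .
\end{equation}
The $\theta$ and $s$ components of \eqref{dual} are
\begin{equation}\label{dual3}
\partial_\theta Z=VG_\theta,\qquad \partial_sZ=\iota'G_\theta+VG_s-g .
\end{equation}
For a mode with $m\ne0$, put $e(s)=\iota(s)+n/m$. For $s>0$, \eqref{constraint} and \eqref{dual3} become
\begin{equation}\label{ODE}
im\,e\chi=Q^s,\qquad eG_\theta=Z,\qquad (e\chi)'+P=-eQ^z,\qquad eG_\theta'+g=im\,eG_s .
\end{equation}

Put $\delta_\ell=c_3\jl^{-\tau-1}$ with $c_3>0$ small. Let $D_\ell$ be the part of $D$ where $s<3\delta_\ell$ or $s>s_1-3\delta_\ell$ if $m\neq0$, and let $D_\ell=D$ if $m=0$. By \eqref{DC}, for $\ell\neq0$,
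\begin{equation}\label{nonres}
|n+m\iota|\ge C^{-1}\jl^{-\tau}\quad\text{on }D_\ell .
\end{equation}

\begin{lem}\label{Gain}
Let $j\ge1$. Suppose that $U\in\mcK$ and $W\in\mcK^\perp$ consist of the single mode $\ell$ and belong to $H^{j-1}(D)$. Then the following norms are finite and at most $C\jl^{p}\|(U,W)\|_{H^{j-1}(D)}$, where $p=p(j,\tau)$:
\begin{enumerate}
\item[1.] those of $Q^s$ and $Z$ in $H^j(D)$;
\item[2.] that of $\chi$ in $H^j(D_\ell)$;
\item[3.] if $\ell\ne0$, those of $G_\theta$ and $G^z$ in $H^j(D_\ell)$, and those of $\partial_1Q^1+\partial_2Q^2$ and $\varpi$ in $H^{j-1}(D_\ell)$.
\end{enumerate}
\end{lem}
\begin{pf}
Since $\Div Q=0$,
\[
\partial_1Q^s=Q^1-\partial_\theta Q^2-y_1\partial_zQ^z,\qquad \partial_2Q^s=Q^2+\partial_\theta Q^1-y_2\partial_zQ^z .
\]
By \eqref{dual}, $\nabla Z=(V\cdot\nabla)G+(DV)^TG-gy$. The right sides contain only derivatives in $\theta$ and $z$, which proves the first assertion. For $\ell=0$, \eqref{zero} gives $\nabla\chi=-Q^zy$. For $\ell\ne0$ we have
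\[
i(n+m\iota)\chi=Q^s,\qquad (n+m\iota)G_\theta=mZ,\qquad (n+m\iota)\varpi=-mg,
\]
together with $G^z=Z-\iota G_\theta$ and $\partial_1Q^1+\partial_2Q^2=-inQ^z$. Now use \eqref{nonres}.
\end{pf}

The spaces $\mcK$ and $\mcK^\perp$ are not preserved by $\nabla_y$. The next lemma computes, to top order, how far the derivatives of their elements are from being orthogonal. A quadratic expression in $\nabla_y^j$ is understood as the sum over all ordered $j$-tuples of derivatives in $y$.

\begin{lem}\label{Orth}
Let $1\le j\le\bar k$, $U\in\mcK\cap\mcX^j$ and $W\in\mcK^\perp\cap\mcX^j$. If $K$ is large enough, then for every $\varepsilon>0$,
\begin{multline*}
\Big|\int_M\mfb_j(\nabla_y^jU,\nabla_y^jW)\Big|+\|y\cdot\nabla_y^jQ\|_{L^2}^2+\|V\cdot\nabla_y^jG\|_{L^2}^2\\
\le\varepsilon\|(U,W)\|_j^2+C_\varepsilon[(U,W)]_j^2 .
\end{multline*}
Here $y$ and $V$ are contracted with the vector index of $Q$ and $G$.
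\end{lem}
\begin{pf}
The three integrals are invariant under $\mbT^2$, so it suffices to treat one mode $\ell$. A product $vv_1$ then means $\operatorname{Re}(v\bar v_1)$. Let $n_i=\|(U,W)\|_{H^i(D)}$. Call a function \emph{negligible} if its $L^2$ norm is at most $C\jl^pn_{j-1}$. Call an integral negligible if it is at most $C\jl^pn_{j-1}n_j$ in absolute value. The exponent $p$ may grow from line to line, but depends only on $j$ and $\tau$, and we choose $K$ larger than its final value. By interpolation,
\[
\jl^Kn_{j-1}n_j\le C(\jl^{Kj}n_0)^{1/j}n_j^{2-1/j}\le\varepsilon n_j^2+C_\varepsilon\jl^{2Kj}n_0^2 .
\]
So we have to show that the three integrals are negligible. For the last two, this follows from the first part of Lemma \ref{Gain}.

If $\ell=0$, then $\nabla_y^j\chi$ and $\nabla_y^jQ-V\nabla_y^jQ^z$ are negligible by \eqref{zero}. Since $V\cdot\nabla_y^jG$ is negligible, so is the first integral.

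Let $\ell\ne0$. Choose cutoff functions of $s$ with $\zeta_0^2+\zeta_1+\zeta_2=1$, whose derivatives are bounded by powers of $\jl$. Here $\zeta_0$ is supported in $s<3\delta_\ell$, $\zeta_2$ in $s>s_1-3\delta_\ell$, and $\zeta_1$ in $\delta_\ell<s<s_1-\delta_\ell$.

\emph{Near the axis.} On the support of $\zeta_0$, the functions $\nabla_y^j\chi$ and $\nabla_y^jG^z$ are negligible. Up to negligible terms, what remains is a sum of integrals $\int\nabla v:\nabla v_1$. Here $v$ and $v_1$ are the compactly supported planar fields $\zeta_0\partial^{j-1}(Q^1,Q^2)$ and $\zeta_0\partial^{j-1}(G^1,G^2)$. Such an integral equals $\int(\Div v\Div v_1+\curl v\curl v_1)$. By Lemma \ref{Gain}, $\Div v$ and $\curl v_1$ are negligible.

\emph{Away from the axis.} For $s>\delta_\ell$ we may replace $\partial_{i_1}\cdots\partial_{i_j}$ by $y_{i_1}\cdots y_{i_j}\partial_s^j$, and commute $\partial_s^j$ with the change of frame, with negligible errors. Write $v^{(j)}=\partial_s^jv$. The functions $(Q^s)^{(j)}$ and $Z^{(j)}$ are negligible. By \eqref{pairing}, we are left with the integral of $(2s)^j(\zeta_1+\zeta_2)(I_1+\vartheta I_2)$, where
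\[
I_1=P^{(j)}G_\theta^{(j)}+\chi^{(j)}g^{(j)}+2j\iota'\chi^{(j)}G_\theta^{(j)},\qquad
I_2=2\chi^{(j)}P^{(j)}+(2j+1)\iota'|\chi^{(j)}|^2 .
\]
On $D_\ell$ each product contains one of the negligible factors $\chi^{(j)}$ and $G_\theta^{(j)}$. This settles the term with $\zeta_2$, and also the case $m=0$.

\emph{The resonant region.} Let $m\ne0$, and work on the support of $\zeta_1$. By the first two equations of \eqref{ODE}, $e\chi^{(j)}$ and $eG_\theta^{(j)}$ are negligible. Differentiate the last two equations $j$ times. Since $e'=\iota'$, we obtain, up to negligible functions,
\begin{align}
e\chi^{(j+1)}+(j+1)\iota'\chi^{(j)}+P^{(j)}&=-e\,(Q^z)^{(j)},\label{d1}\\
eG_\theta^{(j+1)}+j\iota'G_\theta^{(j)}+g^{(j)}&=im\,e\,G_s^{(j)} .\label{d2}
\end{align}
Let $a=(2s)^j\zeta_1$. Multiply \eqref{d1} by $aG_\theta^{(j)}$ and \eqref{d2} by $a\chi^{(j)}$, add, and integrate. The right sides give negligible integrals, because the factor $e$ can be moved onto $G_\theta^{(j)}$ or $\chi^{(j)}$. The leading terms give
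\[
\int ae\,\big(\chi^{(j)}G_\theta^{(j)}\big)'ds=-\int(a\iota'+a'e)\,\chi^{(j)}G_\theta^{(j)}\,ds .
\]
This integration by parts is justified by Friedrichs' mollifier lemma, since $\chi^{(j)}$, $G_\theta^{(j)}$, $e\chi^{(j+1)}$ and $eG_\theta^{(j+1)}$ are in $L^2$. The term with $a'e$ is negligible. Hence $\int aI_1$ is negligible. In the same way, multiplying \eqref{d1} by $2a\vartheta\chi^{(j)}$ shows that $\int a\vartheta I_2$ is negligible.
\end{pf}

\subsection{Existence of Regular Solutions}
We begin with a model operator, from which a continuity argument will start.

\begin{lem}\label{Model}
Let $\mcA=\operatorname{diag}(1,1,1,\Lambda^2)$, where $\Lambda$ is sufficiently large depending on $\bar k$, $\iota$ and $s_1$. If $F$ is smooth and consists of a single mode, then the solution of \eqref{LP} belongs to $\mcX^{\bar k}$.
\end{lem}
\begin{pf}
The solution consists of the same mode $\ell$. Suppose that $U\in H^{j-1}(D)$ for some $1\le j\le\bar k$. We show that $U\in H^j(D)$. The functions $G-Q$ and $g-\Lambda^2\chi$ are smooth, so $y\cdot Q$ and $V\cdot Q$ lie in $H^j$ by Lemma \ref{Gain}. If $\ell=0$, the claim follows from \eqref{zero}.

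Let $\ell\neq0$. Near the axis, Lemma \ref{Gain} shows that $\chi$ and $Q^z$ are in $H^j$, and that the divergence and the curl of $(Q^1,Q^2)$ are in $H^{j-1}$. So $U\in H^j$ there. Away from the axis, $Q-G_\theta\bt\in H^j$. It thus remains to treat $\chi$ and $G_\theta$ on compact subsets of $0<s<s_1$ when $m\ne0$.

Put $Y=(\Lambda\chi,|\bt|G_\theta)$, and let $\Sigma$ be the matrix which exchanges the two components. By \eqref{ODE}, locally,
\[
eY\in H^j,\qquad e\Sigma Y'+\Lambda|\bt|Y+(0,\iota'Y_1)\in H^j .
\]
For $\zeta\in C_c^\infty(0,s_1)$, the function $v=(\zeta Y)^{(j-1)}\in L^2$ therefore satisfies
\[
\mathcal Lv:=e\Sigma v'+\Xi v\in H^1,\qquad \big|\Xi-\Lambda|\bt|\,\mathrm{Id}\big|\le j\max|\iota'| .
\]
We have $|\bt|\ge(2s_1)^{-1/2}$. Extend $e$ and $\Xi$ from the support of $\zeta$ to smooth functions on $\mbR$ which are constant near infinity. For large $\Lambda$ this can be done so that the symmetric part of $\Xi$ is at least $1+3\sup|e'|$.

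Put $v_\varepsilon=(1+\varepsilon\partial_s)^{-1}v\in H^1(\mbR)$ and $r_\varepsilon=e'\Sigma v_\varepsilon'+\Xi'v_\varepsilon$. Then $\mathcal Lv=(1+\varepsilon\partial_s)\mathcal Lv_\varepsilon-\varepsilon r_\varepsilon$, and hence
\[
\mathcal Lv_\varepsilon'=(1+\varepsilon\partial_s)^{-1}(\mathcal Lv)'-r_\varepsilon+\varepsilon\partial_s(1+\varepsilon\partial_s)^{-1}r_\varepsilon .
\]
The $L^2$ norm of the right side is at most $C+2\sup|e'|\,\|v_\varepsilon'\|$, with $C$ independent of $\varepsilon$. By Friedrichs' lemma, $\operatorname{Re}\langle\mathcal Lv_\varepsilon',v_\varepsilon'\rangle\ge(1+\frac52\sup|e'|)\|v_\varepsilon'\|^2$. Thus $\|v_\varepsilon'\|\le C$, and $v\in H^1$.
\end{pf}

\begin{prop}\label{Linear}
Let the coefficients $\bar H,\bar\sigma$ of a subsonic background flow satisfy {\rm(A)} and {\rm(B$_j$)} for $1\le j\le\bar k$, and assume \eqref{DC}. Let $H$ and $\sigma(s)$ be smooth, with $(H,\sigma,\sigma')$ sufficiently close to $(\bar H,\bar\sigma,\bar\sigma')$ in the supremum norm. Then for $0\le j\le\bar k$ and $F\in\mcX^j$, the solution of \eqref{LP} belongs to $\mcX^j$, and
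\begin{equation}\label{tame}
\|U\|_j\le C\big(\|F\|_j+A_j\|F\|_0\big),\qquad A_j=1+|H|_j+|\sigma|_j+|\sigma'|_j .
\end{equation}
\end{prop}
\begin{pf}
Condition (A) is stable under such perturbations, so the Lax--Milgram lemma settles the case $j=0$. Let $j\ge1$. By compactness, (B$_j$) is equivalent to a pointwise inequality
\begin{equation}\label{Bj}
C^{-1}|U|^2\le\mfb_j(U,HU)+C(y\cdot Q)^2+C(V\cdot G)^2,\qquad (G,g)=HU,
\end{equation}
for all $U\in\mbR^4$. This inequality is also stable.

\emph{Step 1: the a priori estimate.} Assume that $U\in\mcX^j$, and put $\Theta=\|F\|_j+A_j\|F\|_0$. Since $H$ is bounded, interpolation gives $|\nabla_y^iH|\le CA_j^{i/j}$ and $\|\nabla_y^{j-i}U\|_0\le C\|U\|_0^{i/j}\|U\|_j^{1-i/j}$. The same argument applies to powers of $T=T_1$ or $T_2$. By the Leibniz rule and Young's inequality,
\begin{equation}\label{comm}
\begin{aligned}
\|\nabla_y^j(HU)-H\nabla_y^jU\|_0&\le\varepsilon\|U\|_j+C_\varepsilon\Theta,\\
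\|T^{Kj}(HU)-HT^{Kj}U\|_0&\le\varepsilon[U]_j+C_\varepsilon\Theta .
\end{aligned}
\end{equation}
The same bounds hold with $\sigma$ or $\sigma'V$ in place of $H$.

We have $T^{Kj}U\in\mcK$ and $T^{Kj}W\in\mcK^\perp$, so these two functions are orthogonal. Hence (A) and \eqref{comm} give $[U]_j\le C\Theta$, and then $[W]_j\le C\Theta$.

Next put $v=\sigma Q-\sigma'\chi V$. Then $[v]_j\le C\Theta$ and $\|v\|_j\le C(\|U\|_j+\Theta)$. By \eqref{BS}, $\|\mcP v_\ell\|_{H^j(D)}\le C\jl^{j-1}\|v_\ell\|_{H^{j-1}(D)}$. Since $K\ge j$, interpolation gives $\|\mcC U\|_j\le\varepsilon\|U\|_j+C_\varepsilon\Theta$. Therefore
\[
\|W\|_j\le C(\|U\|_j+\Theta),\qquad \|\nabla_y^jW-H\nabla_y^jU\|_0\le\varepsilon\|U\|_j+C_\varepsilon\Theta .
\]
Apply \eqref{Bj} to the derivatives $\nabla_y^jU$, integrate, and use Lemma \ref{Orth}. We obtain $\|\nabla_y^jU\|_0^2\le C\varepsilon\|U\|_j^2+C_\varepsilon\Theta^2$. For small $\varepsilon$ this gives \eqref{tame}.

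\emph{Step 2: regularity.} Let $\Pi U=(0,\chi)$, and consider the two segments
\[
\mcA+t\Lambda^2\Pi,\qquad (1-t)\mcA+t(\mathrm{Id}-\Pi)+\Lambda^2\Pi,\qquad 0\le t\le1 .
\]
Together they join $\mcA$ to the operator of Lemma \ref{Model}. Condition (A) holds uniformly along both. Along the first, $G$ is unchanged and $\mfb_j$ increases, so \eqref{Bj} holds. Along the second, \eqref{Bj} holds with $\vartheta=0$ if $\Lambda$ is large, because $H$ is positive definite on $\{\chi=0\}$. So Step 1 applies uniformly along the path.

For the model operator, Lemma \ref{Model}, Step 1 and density show that \eqref{LP} is solvable in $\mcX^j$ for every $F\in\mcX^j$. If this is true at one point of the path, then by a Neumann series it is true within a fixed distance of that point. After finitely many steps we reach $\mcA$.
\end{pf}

\section{Existence and Uniqueness of the Euler Flows and Proof of Theorem \ref{Sharp}}\label{SecEuler}

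In this section $\bar k=k+N_0$. We say that an operation has \emph{bounded loss} if it maps $\mcX^{j+d}$ boundedly to $\mcX^j$ for all integers $j\geq0$, where $d$ is an absolute constant. In particular, $d$ is independent of $K$ and $\bar k$. Comparing the norms $\|\cdot\|_j$ and $|\cdot|_j$, one sees that the following operations have bounded loss:
\begin{itemize}
\item differentiation, and averaging over $\theta$ or $z$;
\item $\partial_\theta^{-1}$ and $\partial_z^{-1}$, on functions of mean zero in that variable;
\item the averages $v\mapsto\int_0^1t^iv(ty,z)\,dt$ for $i\ge0$;
\item division by $s_1-s$, on functions vanishing on $\partial M$;
\item $\sigma\mapsto\sigma'=\int_0^1t\,(\Delta_y\sigma)(ty)\,dt$, on functions of $s$.
\end{itemize}
The Leibniz rule and interpolation give $|vv_1|_j\le C(\|v\|_{j+2}\|v_1\|_2+\|v\|_2\|v_1\|_{j+2})$. They also give $|\Psi(\cdot,v)-\Psi(\cdot,0)|_j\le C\|v\|_{j+2}$ for smooth $\Psi$ and small $\|v\|_2$.

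We first recover the variations of $X$, $\sigma$ and $\beta$ from $U$ and $W$. No small divisor occurs here.

\begin{lem}\label{Recover}
Let $U\in\mcK$ and $W\in\mcK^\perp$ be sufficiently regular.
\begin{enumerate}
\item[1.] There is a unique horizontal field $\xi$ such that $U[\xi]=U$ and $(y^\perp\cdot\xi)_0=0$. It is tangent to $\partial M$.
\item[2.] There are $\mu$, $\dot\sigma(s)$ and $\dot\beta(s)$ with $\curl(G-\mu y)=\dot\sigma V-\dot\beta y^\perp$ and $g=V\mu-\dot\beta$.
\end{enumerate}
Both constructions are linear and have bounded loss, in the scale $\mcX^j$ and in the scale $C^j$.
\end{lem}
\begin{pf}
Let $\xi_1=-y\int_0^1tQ^z(ty,z)\,dt$, so that $\Div\xi_1=-Q^z$. Then $(\hat Q,\hat\chi)=U-U[\xi_1]$ satisfies \eqref{constraint} and $\hat Q^z=0$. By \eqref{zero}, its mode $\ell=0$ vanishes. By the planar divergence theorem, $y\cdot\hat Q=V\hat\chi$ has mean zero in $\theta$. Hence so has $\hat\chi$.

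The field $\xi_2=-\be_3\times\nabla\partial_\theta^{-1}\hat\chi$ is divergence free, and $y\cdot\xi_2=\hat\chi$. So $U-U[\xi_1+\xi_2]=(\check Q,0)$, where $\check Q$ is divergence free and parallel to $y^\perp$. Therefore $\check Q$ is invariant under rotations, and it has mean zero in $z$. The field $\xi=\xi_1+\xi_2+\partial_z^{-1}\check Q$ has the required properties.

On $\partial M$ we have $V\chi=y\cdot Q=0$ and $\chi_0=0$. Since $\iota(s_1)$ is irrational, $\chi=0$ there, so $\xi$ is tangent. If $\xi$ is horizontal and $U[\xi]=0$, then $\xi=\eta y^\perp$ with $\partial_\theta\eta=V\eta=0$. This gives uniqueness.

For the second part, take $\dot\sigma=\varpi_0$, $\dot\beta=-g_0$ and $\mu_0=0$. Take $\mu_\ell=-\varpi_\ell/(im)$ if $m\ne0$, and $\mu_\ell=g_\ell/(in)$ if $m=0\ne n$. The identities follow from \eqref{ident} and \eqref{dual2}.
\end{pf}

\begin{prop}\label{Existence}
The existence assertion of Theorem \ref{General} holds.
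\end{prop}
\begin{pf}
Identify $\mbR^2$ with $\mathbb C$, and look for $X=\Phi\circ\bar X\circ Y$ with
\[
Y(y,z)=\big(\exp(i\phi)(y+(s_1-s)v),\ z+\zeta\big).
\]
Here $\phi,\zeta$ are real functions and $v$ is a complex function on $M$. If they are small in $C^1$, then $Y$ is a diffeomorphism of $M$. The unknown is $x=(\phi,v,\zeta,\sigma-\bar\sigma,\beta-\bar\beta)$, and the equation is $\mcF(x)=(\mcF_1,\mcF_2)=0$.

\emph{Step 1: an approximate inverse.} We claim that there is an absolute constant $d\geq2$ with the following property. Let $N$ be large and $\epsilon$ small, and let $x$ be smooth with $\|x\|_d$ small. Then
\begin{equation}\label{NM1}
\|\mcF(x)\|_j\le C(\epsilon+\|x\|_{j+d}),\qquad 0\le j\le\bar k,
\end{equation}
and there is $\dot x$ such that, for all $x_*$ with $\|x_*\|_d$ small,
\begin{gather}
\|\dot x\|_j\le C\big(\|\mcF(x)\|_{j+d}+\|x\|_{j+d}\|\mcF(x)\|_d\big),\qquad 0\le j\le\bar k-d,\label{NM2}\\
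\|\mcF(x+x_*)\|_0\le C\big(\|x_*-\dot x\|_d+\|x_*\|_d^2+\|\dot x\|_d\|\mcF(x)\|_d\big).\label{NM3}
\end{gather}

The map $\mcF$ is a smooth function of the derivatives of $x$ up to order two, and $\mcF(0)=O(\epsilon)$. This gives \eqref{NM1}. In the same way, $A_j\le C(1+\|x\|_{j+4})$.

Since $\Div\mcF_1=0$, the homotopy formula gives $\curl\mathcal G=\mcF_1$ for
\[
\mathcal G(y,z)=\int_0^1(\mcF_1^1,\mcF_1^2,t\mcF_1^z)(ty,z)\times y\,dt .
\]
Solve \eqref{LP} with $F=(-\mathcal G,\mcF_2)$ by Proposition \ref{Linear}. Apply Lemma \ref{Recover} to $U$ and $W$, and add $(\mu/\beta)V$ to the horizontal field found there. This is possible because $b'\neq0$, so that $\beta\ne0$. We obtain a field $\xi$ tangent to $\partial M$, and \eqref{lin} gives
\begin{equation}\label{quadratic}
\mcF+\delta\mcF=\big(-\curl(\xi\times\mcF_1),\ \Div(\mcF_2\,\xi)\big).
\end{equation}

It remains to realize $\xi$ by a variation of $x$. Write $DY\xi=(\exp(i\phi)a,\dot\zeta)$ with $a$ complex, and put
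\[
\dot\phi=\frac{\operatorname{Im}(\bar ya)}{2s_1},\qquad \dot v=\frac{a-i\dot\phi y}{s_1-s}-i\dot\phi v .
\]
The numerator $a-i\dot\phi y$ vanishes on $\partial M$, because $DY\xi$ is tangent. The variation of $Y$ in the direction $\dot x=(\dot\phi,\dot v,\dot\zeta,\dot\sigma,\dot\beta)$ is $DY\xi$. The construction of $\dot x$ consists of one use of \eqref{tame} and a fixed number of products and operations with bounded loss. This proves \eqref{NM2}. Taylor's formula and \eqref{quadratic} give \eqref{NM3}.

\emph{Step 2: the iteration.} We use Moser's scheme with an approximate inverse \cite{Moser,Zeh}. We give the details because only a finite range of norms is available.

Let $S_t$ discard the modes with $\jl^K>t$, and apply to the others a standard smoothing operator on $D$ at frequency $t$ which commutes with rotations. It preserves functions of $s$. For $j\le j'$,
\[
\|S_tx\|_{j'}\le Ct^{j'-j}\|x\|_j,\qquad \|x-S_tx\|_j\le Ct^{j-j'}\|x\|_{j'} .
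\]
Take $N_0\ge13d$, and put $l=\bar k-d$, so that $l>24d$. Starting from $x_0=0$, define
\[
x_{i+1}=x_i+S_{t_i}\dot x_i,\qquad t_{i+1}=t_i^{3/2}.
\]
We show by induction that
\begin{equation}\label{induction}
\|x_i\|_{l+2d}\le\eta\,t_i^{5d},\qquad \|\mcF(x_i)\|_0\le\eta\,t_i^{-l/2},\qquad\text{where }\eta=C_*\epsilon\,t_0^{l/2}.
\end{equation}
Here $C_*\geq1$ is chosen so that this holds for $i=0$. We fix $t_0$ large, and then take $\epsilon_0$ so small that $\eta$ is small.

Assume \eqref{induction} up to the index $i$, and that $\|x_i\|_d$ is small. By \eqref{NM1}, $\|\mcF(x_i)\|_{\bar k}\le C\eta t_i^{5d}$. Since $l/2+5d\le\bar k$, interpolation gives $\|\mcF(x_i)\|_d\le C\eta t_i^{d-l/2}$. Apply \eqref{NM2} with $j=0$ and $j=l$, and interpolate:
\begin{equation}\label{step}
\|\dot x_i\|_j\le C\eta\,t_i^{(d-l/2)(1-j/l)+5dj/l},\qquad 0\le j\le l .
\end{equation}
In particular $\|\dot x_i\|_d\le C\eta t_i^{2d-l/2}$. These bounds are summable, so $\|x_{i+1}\|_d\le C\eta$ remains small. Moreover, by \eqref{NM3} and the properties of $S_t$,
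\[
\|x_{i+1}\|_{l+2d}\le C\eta t_i^{7d}\le\eta t_{i+1}^{5d},\qquad
\|\mcF(x_{i+1})\|_0\le C\eta t_i^{6d-l}\le\eta t_{i+1}^{-l/2},
\]
if $t_0$ is large. This proves \eqref{induction}.

For $j=l-10d$ the exponent in \eqref{step} equals $-40d^2/l<0$. So $x_i$ converges in $\mcX^{\bar k-11d}$ to a zero $x$ of $\mcF$, with $\|x\|_{\bar k-11d}\le C\epsilon$. Since $\bar k-11d\ge k+3$, this gives the bound in $C^{k+1}$.
\end{pf}

\begin{prop}\label{Uniqueness}
The uniqueness assertion of Theorem \ref{General} holds.
\end{prop}
\begin{pf}
Let $X$ be the solution just constructed, and put $Y=X^{-1}\circ\tilde X$. The flow defined by $\tilde X$ does not change if $\tilde X$ is composed on the right with a diffeomorphism preserving $s$ and the flux form $ds\wedge(d\theta-\iota\,dz)$. The maps
\[
(y,z)\mapsto(\exp(i\iota\zeta)y,\ z+\zeta),\qquad (y,z)\mapsto(\exp(i\phi)y,\ z),
\]
with small $\zeta(y,z)$ and $\phi(s)$, have this property. Composing with the inverse of the first map, for $\zeta=Y^z-z$, we arrange that $Y^z=z$. The mean of $\bar y(Y^1+iY^2)$ over a torus is $2s$ times a function of $s$ close to $1$. The second map multiplies it by $\exp(i\phi)$, so we can make it real. We may thus assume that $Y=\mathrm{id}+\xi$, where $\xi$ is horizontal, small in $C^{k-2}$, and $(y^\perp\cdot\xi)_0=0$.

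Since $Y$ preserves $\partial M$, the field $\hat\xi=\xi+|\xi|^2y/(4s_1)$ is tangent to $\partial M$. Let $U=U[\hat\xi]\in\mcK$ and $(G,g)=\mcA U$, with $\mcA$ taken at $X$. Both $X$ and $X\circ Y$ solve \eqref{E}. So \eqref{linE} and Taylor's formula give
\[
|V\times\curl G+g\,y|\le C\|\hat\xi\|_{C^2}^2 .
\]
Multiply by $\hat\xi$ and integrate by parts. By (A), $\|U\|_{L^2}^2\le C\|\hat\xi\|_{C^2}^3$. Lemma \ref{Recover} and interpolation now give, for an absolute constant $d_1$,
\[
\|\hat\xi\|_{C^2}\le C\|U\|_{H^{d_1}}\le C\|U\|_{L^2}^{3/4}\|U\|_{H^{4d_1}}^{1/4}\le C\|\hat\xi\|_{C^2}^{9/8},
\]
provided that $N_0\ge4d_1+3$. For small $\epsilon_0$ and $\epsilon_1$ this forces $\hat\xi=0$, and hence $\xi=0$.
\end{pf}

Propositions \ref{Existence} and \ref{Uniqueness} prove Theorem \ref{General}, and with it Theorems \ref{Main} and \ref{Tokamak}. We conclude with the loss of regularity at a resonant surface.

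\medskip
\begin{pf}[Proof of Theorem \ref{Sharp}]
Suppose that $\epsilon^{-1}\|B_\epsilon-\bar B\|_{C^\kappa}$ stays bounded along a sequence $\epsilon\to0$. By Theorem \ref{Main}, a subsequence of $(X_\epsilon-\bar X)/\epsilon$ converges in $C^k$ to some $D\bar X\,\xi$. Let $U=U[\xi]$. By \eqref{linE}, the pair $(G,g)$ in \eqref{Gg} satisfies \eqref{dual}. On $\partial M$, $\chi$ is a nonzero multiple of $\cos(m\theta+nz)$. Also $(B_\epsilon-\bar B)\circ\bar X/\epsilon\to-b'\chi$. Hence, for some $\kappa'>\nu(r_0)$, $\chi$ is of class $C^{\kappa'}$ near the torus $s=s_0$ which corresponds to $r_0$.

We now pass to the mode $\ell=(m,n)$. Then $\chi(s_1)\ne0$, the equations \eqref{ODE} hold, and $e$ has a simple zero at $s_0$ and no other zero. Note that $n\ne0$, since $\iota\neq0$.

Multiply \eqref{dual} by the complex conjugate of $\xi$ and integrate over $\{s<s_0\}$. The boundary term is a multiple of $\bar\chi Z$ at $s_0$, and $Z=eG_\theta$ vanishes there. By \eqref{helicity}, the integral of $U\cdot HU+\sigma(2\chi P+\iota'\chi^2)$ over $\{s<s_0\}$ is therefore zero. The lower bound \eqref{Newcomb} applies on $(0,r_0)$, since $nw+m\omega$ vanishes at $r_0$. We conclude that $\chi=0$ for $s\le s_0$. Consequently
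\begin{equation}\label{flat}
|\chi(s)|\le C|s-s_0|^{\kappa'}\quad\text{near }s_0 .
\end{equation}

By \eqref{ident}, we may add $(\sigma\eta y,V(\sigma\eta))$ to $(G,g)$ without affecting \eqref{dual}, where $\eta$ is as in \eqref{eta}. After this change,
\[
(G,g)=HU+\sigma(\chi\bt,\,P+\iota'\chi).
\]
Since $H$ is positive definite on $\{\chi=0\}$, the quantities $\chi$, $G_\theta$, $Q^s$ and $Z$ determine $U$. So \eqref{ODE} is a system $eY'=\Xi(s)Y$ for $Y=(\chi,G_\theta)$, with smooth $\Xi$. At $s_0$ we have $Q^s=Z=0$, and \eqref{plane} applies with $\tilde a_2=a_2+\sigma$ and $\tilde a_3=a_3+\sigma\iota'$ in place of $a_2$ and $a_3$. Therefore
\[
\Xi(s_0)=\begin{pmatrix}\tilde a_2/a_1-\iota'&-1/a_1\\ \tilde a_2^2/a_1-\tilde a_3&-\tilde a_2/a_1\end{pmatrix}.
\]
This matrix has trace $-\iota'$. By \eqref{Suydam}, its determinant is $-\nu(\nu+1)\iota'^2$, where $\nu=\nu(r_0)$. The exponents of the system at $s_0$ are thus $\nu$ and $-\nu-1$, and both eigenvectors have a nonzero first component.

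In the variable $-\log(s-s_0)$, the system has constant coefficients up to an integrable error. By Levinson's theorem \cite[Ch.~3, Theorem 8.1]{CL}, it has a basis of solutions asymptotic to $(s-s_0)^\nu$ and $(s-s_0)^{-\nu-1}$ times these eigenvectors. Our solution is bounded, and it is nontrivial on $(s_0,s_1]$. Hence $(s-s_0)^{-\nu}\chi(s)$ has a nonzero limit as $s\to s_0^+$. This contradicts \eqref{flat}.

The last assertion of the theorem follows because the resonant radii are dense and $\nu$ is continuous on $(0,R]$.
\end{pf}

\end{document}
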